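# Einstein relation in the thermodynamic limit for one-dimensional driven lattice gases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Katz–Lebowitz–Spohn lattice gas in dimension one, with any finite-range interaction and any positive local exchange rates, driven by a constant field $E$. Its steady states are in general unknown. We prove that the stationary current divided by $E$ approaches the product of compressibility and diffusion coefficient, uniformly in the density and in the size of a large system. In particular, the thermodynamic limit may be taken before the limit $E\to0$. We also derive the hyperbolic hydrodynamic equation, beyond shocks, for fields that vanish arbitrarily slowly. No gradient condition or attractiveness is assumed. Like Faggionato, Gantert and Salvi, we deduce linear response from an a priori bound on a Radon–Nikodym derivative. Here the bound concerns steady states tilted by the current through one bond.

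*MSC:* 60K35, 82C22, 82C70.

*Keywords:* driven lattice gas, steady states, linear response, Einstein relation, nongradient systems.

## 1. Introduction

The driven lattice gas was proposed by Katz, Lebowitz and Spohn [KLS] as a model of ionic conduction. Particles occupy the sites of a lattice, at most one per site. They interact through a Hamiltonian and hop to empty neighbouring sites, while an external field $E$ favours one direction. On a ring with $L$ sites and $N$ particles, the gas reaches a steady state that carries a current $J_{L,N}(E)$. For $E=0$ this state is the canonical Gibbs measure. For $E\neq0$ it is known only for specially chosen rates.

With the temperature set to one, linear response theory predicts
$$J_{L,N}(E)\approx E\,\sigma(\rho),\qquad \sigma(\rho)=\chi(\rho)D(\rho),\qquad \rho=N/L,\tag{1.1}$$
where $\chi$ is the compressibility and $D$ the bulk diffusion coefficient at equilibrium. This is the Einstein relation for collective transport.

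Conductivity is measured on a macroscopic sample, so the natural order of limits is $L\to\infty$ first and $E\to0$ afterwards. The classical derivations [KLS, S] differentiate at $E=0$ before the volume or the time is sent to infinity. Varadhan and Yau [VY] identified $D$ for general rates, and Bertini, Faggionato and Gabrielli [BFG] treated fields of order $1/L$. When the steady state is explicit, (1.1) is a computation. For general rates the exchange of limits has, to our knowledge, remained open in every dimension. The analogous question for one particle is much better understood: see [GMP, GGN, FGS, BX] for random media and [Lo] for a tagged particle.

A related problem concerns the evolution on the hyperbolic scale $M$. After shocks form, the hydrodynamic limit is known for attractive systems [R, BGRS]. Without attractiveness, the compensated compactness method of Fritz [F, FT] uses explicit invariant measures and requires, in our notation, $E\ll M^{-1/2}$.

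We obtain two results in dimension one. First, (1.1) holds as $E\to0$ and $L\to\infty$ in any order, and it also holds for the shift-ergodic steady states of the infinite system. Second, the hyperbolic limit with flux $\sigma$ holds however slowly $E$ tends to zero.

Our argument is organized like the treatment of Mott hopping by Faggionato, Gantert and Salvi [FGS]. They bound the density of an unknown steady state with respect to equilibrium, uniformly in the bias. Weak compactness and duality with square integrable forms then give linear response. We take the same two steps, replacing their $L^p$ norm by a local Dirichlet form, as in [Lo].

Applied to the steady state itself, this only gives $J/E\approx\int\sigma(r)\,m(dr)$, where $m$ is the law of the local density. It does not prevent the gas from separating into phases on scales much larger than $1/E$. We therefore apply both steps to steady states tilted by the current through one bond. Moving that bond multiplies the state by an explicit factor, which yields an integration by parts formula for $m$. The formula shows that any spreading of $m$ produces a large term of favourable sign. Tilts of opposite signs then bound the current from both sides.

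Several other tools are borrowed: tilted generators [LS], exponentials of the height function [Ga], the local entropy argument of Holley and Stroock [HS], Widom's particle deletion [W], and the logarithmic passage to viscosity solutions [ES]. Our argument needs a height function and leaves dimensions $d\ge2$ open. It gives no rate of convergence.

**Outline of the paper.** Section 2 contains the model and Theorems 1–4. Theorems 1 and 2 are proved in Sections 3 and 4. Theorem 3 is proved in Sections 5 and 7, and Theorem 4 in Section 6. Appendix A contains three lemmas on the equilibrium gas.

## 2. Model and main results

Let $\mathbb T$ be either $\mathbb Z/L\mathbb Z$ or $\mathbb Z$; in the second case we put $L=\infty$. Bond $x$ joins the sites $x$ and $x+1$. For $\eta\in\{0,1\}^{\mathbb T}$, let $\eta^x$ be obtained by exchanging $\eta_x$ and $\eta_{x+1}$. Set
$$(\tau_x\eta)_y=\eta_{x+y},\quad \tau_x\varphi=\varphi\circ\tau_x,\quad \nabla_x\varphi(\eta)=\varphi(\eta^x)-\varphi(\eta),\quad s_x=\eta_x-\eta_{x+1}.$$
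A function is *odd at $x$* if it changes sign under $\eta\mapsto\eta^x$, and *even at $x$* if it is unchanged. It is *local* if it depends on finitely many sites.The generator is $\mathcal L_E=\sum_x c^E_x\nabla_x$, with $E\ge0$. We assume:

- **(A1)** The Hamiltonian is $H=\sum_x\tau_x\Phi$ with $\Phi$ local.
- **(A2)** $c_x^E=(\tau_x\kappa^E)\exp\{-\tfrac12\nabla_xH+\tfrac12Es_x\}$, where $\kappa^E>0$ is even at $0$ and depends on a fixed finite set of sites.
- **(A3)** $\kappa^E\to\kappa^0$ as $E\to0$.

Assumption (A2) is local detailed balance. Heat bath and Metropolis rates are covered, and negative fields are handled by reflecting the lattice. We write $c_x=c_x^0$. We fix $R\geq1$ such that $\kappa^E$, and every term of $H$ involving site $0$ or $1$, depends only on $[-R,R]$.

On $\mathbb Z$, a *height function* satisfies $h(x)-h(x-1)=-\eta_x$. An exchange at bond $x$ adds $s_x$ to $h(x)$.

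We recall some equilibrium facts. For each chemical potential $\gamma$ there is a unique Gibbs measure on $\mathbb Z$. It is given by a transfer matrix and is exponentially mixing. Its density is $r=P'(\gamma)$, where the pressure $P$ is analytic and $\chi(r)=P''(\gamma)>0$. We call this measure $\pi_r$, and let $\pi_0,\pi_1$ be the empty and the full state. Every shift-invariant probability that is reversible for all the exchanges at $E=0$ is a mixture of the $\pi_r$ [Ge].

Let $\mathcal H_r$ be the space of functions in $L^2(\pi_r)$ that are odd at $0$, with scalar product $\langle u,v\rangle_r=\frac12\pi_r(c_0uv)$. Let $\mathcal E_r$ be the closure of the functions $\nabla_0\Gamma_f$, where $f$ is local and $\Gamma_f=\sum_x\tau_xf$. Define
$$\sigma(r)=\inf_f\|s_0+\nabla_0\Gamma_f\|_r^2.\tag{2.1}$$
By [VY], $D=\sigma/\chi$ is the diffusion coefficient in the hydrodynamic equation at $E=0$. The function $\sigma$ is continuous on $[0,1]$ and vanishes at the endpoints (Lemma A.3). We extend it by zero to $\mathbb R$.

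Call $v\in\mathcal H_r$ *closed* if, almost surely, $\sum_{i=1}^j(\tau_{x_i}v)(\eta^{(i-1)})=0$ along every finite path $\eta^{(i)}=(\eta^{(i-1)})^{x_i}$ with $\eta^{(0)}=\eta^{(j)}=\eta$. We use the structure theorem for closed forms of [VY], whose mixing hypotheses always hold in dimension one:
$$\text{for }0<r<1,\text{ every closed }v\in\mathcal H_r\text{ belongs to }\mathbb Rs_0+\mathcal E_r.\tag{2.2}$$

We now introduce the tilted states. Fix $K\ne0$ and $A\geq 1$, let $E>0$, and put $\theta=KE$ and
$$\mathcal L^x\varphi(\eta)=\mathcal L_E\varphi(\eta)+c_x^E(\eta)\,(e^{\theta s_x}-1)\,\varphi(\eta^x).$$
The height process then satisfies
$$\frac d{dt}\mathbb E\big[e^{\theta h_t(x)}\varphi(\eta_t)\big]=\mathbb E\big[e^{\theta h_t(x)}\mathcal L^x\varphi(\eta_t)\big].\tag{2.3}$$

Write $|\nu|$ for the mass of a measure. A *tilted family* with eigenvalue $\lambda$ and error $\varepsilon$ is a collection $(\nu_x)_{x\in\mathbb T}$ of measures on $\{0,1\}^{\mathbb T}$ such that $\sum_x|\nu_x|=1$ and:

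- **(T1)** $\nu_{x+1}=e^{\theta(\rho_x-\eta_{x+1})}\nu_x$ for some numbers $|\rho_x|\le A$;
- **(T2)** $|\nu_x(\mathcal L^x\varphi)-\lambda\nu_x(\varphi)|\le\varepsilon_x\|\varphi\|_\infty$ for all local $\varphi$, where $\sum_x\varepsilon_x=\varepsilon$.

On a ring we require $\varepsilon=0$.

Let $\Lambda$ be a finite interval or the whole ring, and let $H_\Lambda$ be the sum of the terms of $H$ contained in $\Lambda$. For a measure $\nu$ set $g(\xi)=e^{H_\Lambda(\xi)}\nu(\eta|_\Lambda=\xi)$. Up to a constant, this is the Radon–Nikodym derivative of the marginal of $\nu$ with respect to a Gibbs measure in $\Lambda$. A bond $y$ is *interior* to $\Lambda$ if $[y-R,y+R]\subset\Lambda$, and then we set
$$\mathcal D_y^\Lambda(\nu)=\sum_\xi e^{-H_\Lambda(\xi)}\big(\nabla_y\sqrt g(\xi)\big)^2 .$$

Everything rests on the following a priori bound.

**Theorem 1.** *Let $n=\lfloor\min(E^{-1},L)/10\rfloor$. There is a constant $C$, depending only on the model, $K$ and $A$, such that whenever $n\ge C$ every tilted family satisfies*
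$$\sum_x\mathcal D_x^{[x-n,x+n]}(\nu_x)+|\lambda|\le C(E^2+\varepsilon).$$

The second result controls the response of the tilted states.

**Theorem 2.** *There is a function $\delta$, depending only on the model and tending to $0$ at infinity, with the following property. Consider a sequence of tilted families with $K,A$ fixed, $E\to0$, $L\to\infty$ (or $L=\infty$) and $\varepsilon=o(E^2)$. Suppose that $\sum_x|\nu_x|\,|\rho_x-\rho|\to0$ for some $\rho$. Then $\rho\in[0,1]$ and*
$$\limsup\frac{\lambda}{|\theta|E}\le \operatorname{sgn}(K)\,\sigma(\rho)+\delta(|K|).$$

Let $\mu^E_{L,N}$ be the steady state on the ring with $N$ particles, and let $J_{L,N}(E)=\mu^E_{L,N}(c_0^Es_0)$. On $\mathbb Z$, let $\mathcal I_E$ be the set of shift-invariant stationary probabilities. Under each of them the empirical density $\rho(\eta)$ exists almost surely.

**Theorem 3 (Einstein relation).**

*(i) On rings,*
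$$\lim_{E\downarrow0,\ L\to\infty}\ \max_{0\le N\le L}\Big|\frac{J_{L,N}(E)}E-\sigma\Big(\frac NL\Big)\Big|=0,$$
*with no relation imposed between $E$ and $L$.*

*(ii) On $\mathbb Z$,*
$$\lim_{E\downarrow0}\ \sup_{\mu\in\mathcal I_E}\Big|\frac{\mu(c_0^Es_0)}E-\int\sigma(\rho(\eta))\,\mu(d\eta)\Big|=0.$$

**Theorem 4.** *On $\mathbb Z$, let $E\to0$ and $M\to\infty$ with $ME/\log(1/E)\to\infty$. Take deterministic initial heights with $M^{-1}h_0(\lfloor Mx\rfloor)\to u_0(x)$ for all $x$. Then, for all $t\geq0$ and $x\in\mathbb R$,*
$$M^{-1}h_{tM/E}(\lfloor Mx\rfloor)\to u(t,x)\quad\text{in }L^1,$$
*where $u$ is the Lipschitz viscosity solution of $\partial_tu=\sigma(-\partial_xu)$ with $u(0,\cdot)=u_0$.*

The density $-\partial_xu$ is the entropy solution of $\partial_t\rho+\partial_x\sigma(\rho)=0$. Concavity of $\sigma$ is not needed.

## 3. Proof of Theorem 1

Constants $c,C>0$ depend only on the model, $K$ and $A$. Put $\bar c_y=(\tau_y\kappa^E)e^{-\nabla_yH/2}$. For $y$ interior to $\Lambda$, both $e^{-H_\Lambda}c_y$ and $e^{-H_\Lambda}\bar c_y$ are even at $y$. We use three elementary properties of $\mathcal D$.

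First, if $q$ is the marginal of $\nu$ on $\Lambda$, then
$$\mathcal D^\Lambda_y(\nu)=\sum_\xi\Big(\sqrt{q(\xi^y)e^{\nabla_yH(\xi)}}-\sqrt{q(\xi)}\Big)^2.$$
By Cauchy–Schwarz, this increases with $\Lambda$.

Second, let $\psi$ depend only on $\Lambda$ and be odd at $y$, and let $b$ be $c_y$ or $\bar c_y$. Then
$$|\nu(b\psi)|=\tfrac12\Big|\sum_\xi e^{-H_\Lambda}\,b\,\psi\,\nabla_yg\Big|\le C\big(\mathcal D^\Lambda_y(\nu)\,\nu(\psi^2)\big)^{1/2}.\tag{3.1}$$

Third, if $F$ depends only on $\Lambda$, $c\le F\le C$ and $|\nabla_yF|\le CE$, then
$$\mathcal D_y^\Lambda(F\nu)\le C\big(\mathcal D^\Lambda_y(\nu)+E^2|\nu|\big).\tag{3.2}$$

**Lemma 3.1.** *Let $\nu$ be a probability with $|\nu(\mathcal L^0\varphi)-\lambda\nu(\varphi)|\le\varepsilon\|\varphi\|_\infty$ for all local $\varphi$, where $\varepsilon=0$ on a ring. Then*
$$\sum_{|y|\le n}\mathcal D_y^{[-2n,2n]}(\nu)\le Cn(E^2+\varepsilon).$$

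*Proof of Theorem 1.* Let $d_y=\mathcal D_y^{[y-n,y+n]}(\nu_y)$. If $|y-x|\le n$, then (T1) gives $\nu_y=F\nu_x$ with $F$ as in (3.2). Lemma 3.1, applied to $\nu_x/|\nu_x|$, and monotonicity yield
$$\sum_{|y-x|\le n}d_y\le Cn(E^2|\nu_x|+\varepsilon_x).$$
Summing over $x$ gives $\sum_yd_y\le C(E^2+\varepsilon)$. Finally, (T2) with $\varphi=1$ and (3.1) give $|\lambda|\le CE(\sum_yd_y)^{1/2}+CE^2+\varepsilon$. ∎

*Proof of Lemma 3.1.* **Step 1: spreading the tilt.** Let
$$F=\exp\Big\{-\frac\theta n\sum_{y=1}^{n-1}(\eta_1+\dots+\eta_y)\Big\}.$$
This function satisfies the conditions of (3.2). Put $\theta_y=\theta/n$ for $0\le y<n$, and $\theta_y=0$ otherwise. Then $\mathcal L^0(F\varphi)=F\tilde{\mathcal L}\varphi$, where
$$\tilde{\mathcal L}\varphi=\sum_y\tilde c_y\nabla_y\varphi+V\varphi,\qquad \tilde c_y=c^E_ye^{\theta_ys_y}=\bar c_y(1+O(E)),$$
$$V=\sum_yc_y^E(e^{\theta_ys_y}-1)=\frac\theta n\sum_{y=0}^{n-1}\bar c_ys_y+O(E^2).$$

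Let $\tilde\nu$ be the probability proportional to $F\nu+E^4\beta$, where $\beta$ is the Bernoulli$(1/2)$ product measure. Let $\Lambda\supset[-2n,2n]$ be an interval or the whole ring, and let $\varphi$ depend only on $\Lambda$. Since $|\lambda|\le CE+\varepsilon$,
$$|\tilde\nu(\tilde{\mathcal L}\varphi)-\lambda\tilde\nu(\varphi)|\le C(\varepsilon+E^4|\Lambda|)\|\varphi\|_\infty.$$
Using this also for the constant function, we eliminate $\lambda$:
$$-\sum_y\tilde\nu(\tilde c_y\nabla_y\varphi)\le\operatorname{Cov}_{\tilde\nu}(V,\varphi)+C(\varepsilon+E^4|\Lambda|)\|\varphi\|_\infty.\tag{3.3}$$

**Step 2: entropy balance.** From now on $q$, $g$ and $\mathcal D$ refer to $\tilde\nu$. Let $S(\Lambda)$ be the sum of $\mathcal D^\Lambda_y$ over the interior bonds. Take $\varphi=\log g$ in (3.3). Then
$$\|\varphi\|_\infty\le C\big(|\Lambda|+\log(1/E)\big),\qquad\tilde\nu(\varphi^2)\le C|\Lambda|^2.$$
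As $\varepsilon=0$ on rings, the last term of (3.3) is at most $C\varepsilon|\Lambda|+CE^2|\Lambda|^2/n$. We estimate the other terms in turn.

*Interior bonds.* The inequality $\log t\le2(\sqrt t-1)$ gives
$$\tilde\nu(\tilde c_y\nabla_y\varphi)\le2\sum_\xi e^{-H_\Lambda}\tilde c_y\sqrt g\,\nabla_y\sqrt g\le-c\,\mathcal D_y^\Lambda+CE^2.$$

*The covariance.* For $t\geq t'>0$ we have $|t\log t-t'\log t'|\le(t-t')(1+|\log t|)$. Pairing $\xi$ with $\xi^y$ as in (3.1), we get $|\tilde\nu(\bar c_ys_y\varphi)|\le C|\Lambda|(\mathcal D^\Lambda_y)^{1/2}$. Together with (3.1), this gives
$$|\operatorname{Cov}_{\tilde\nu}(V,\varphi)|\le C|\Lambda|\big(E\sqrt{S(\Lambda)/n}+E^2\big).$$

*Boundary bonds.* Suppose $\Lambda\ne\mathbb T$. Let $\Lambda'$ be $\Lambda$ enlarged by $3R$ sites on each side, or the whole ring if this does not fit. Let $q',g'$ be the corresponding marginal and density. At most $C$ non-interior bonds touch $\Lambda$, and each such bond $y$ is interior to $\Lambda'$. We have
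$$\tilde\nu(\tilde c_y\nabla_y\varphi)=\sum_{\xi\in\{0,1\}^{\Lambda'}}\big[(q'\tilde c_y)(\xi)-(q'\tilde c_y)(\xi^y)\big]\,(\nabla_y\varphi(\xi))_+ .$$
The bracket is at most $Ce^{-H_{\Lambda'}}\sqrt{g'}\,\big(|\nabla_y\sqrt{g'}|+E\sqrt{g'}\big)$.

Moreover $e^{\nabla_y\varphi}\le C\sum_Tq(T\xi)/q(\xi)$, where $\xi=\eta|_\Lambda$ and $T$ runs over the maps that flip a subset of $\{y,y+1\}\cap\Lambda$. Hence $\tilde\nu(e^{\nabla_y\varphi})\le C$, and so $\tilde\nu((\nabla_y\varphi)_+^2)\le C$. By Cauchy–Schwarz and monotonicity,
$$\tilde\nu(\tilde c_y\nabla_y\varphi)\le C\big((\mathcal D_y^{\Lambda'})^{1/2}+E\big)\le C\big(\sqrt{S(\Lambda')-S(\Lambda)}+E\big).$$

Inserting these estimates in (3.3), we obtain
$$S(\Lambda)\le C\Big[\frac{E^2|\Lambda|^2}n+\varepsilon|\Lambda|+\mathbf 1_{\Lambda\ne\mathbb T}\big(E+\sqrt{S(\Lambda')-S(\Lambda)}\big)\Big].\tag{3.4}$$

**Step 3: iteration.** If $L\le1/E$, then (3.4) gives $S(\mathbb T)\le CnE^2$ directly.

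Otherwise $n$ is comparable to $1/E$. Put $\Lambda_0=[-2n,2n]$, $\Lambda_{j+1}=\Lambda_j'$ and $S_j=S(\Lambda_j)$. Since $C\sqrt t\le nt+C^2/n$, (3.4) gives
$$(n+1)S_j\le Cn(E^2+\varepsilon)(1+j/n)^2+nS_{j+1}.$$
As $S_j\le C(n+j)$, we may iterate indefinitely:
$$S_0\le C(E^2+\varepsilon)\sum_{j\geq0}\Big(\frac n{n+1}\Big)^j\Big(1+\frac jn\Big)^2\le Cn(E^2+\varepsilon).$$

It remains to return from $\tilde\nu$ to $\nu$. Removing $E^4\beta$ changes $\sqrt g$ by $O(E^2)$ in $\ell^2(e^{-H_\Lambda})$, and the factor $F$ is removed by (3.2). ∎

## 4. Proof of Theorem 2

We pass to a subsequence along which the upper limit is attained, and take further subsequences freely.

**Step 1: the state seen from the tilted bond.** Put $\bar\nu(\varphi)=\sum_x\nu_x(\tau_x\varphi)$. Fix local functions $\varphi,\psi$, with $\psi$ odd at $0$. Theorem 1, (3.1), (T1) and (T2) give, far enough along the sequence,
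$$|\bar\nu(c_0\psi)|\le CE\,\bar\nu(\psi^2)^{1/2},\tag{4.1}$$
$$\bar\nu(\tau_1\varphi-\varphi)=\theta\,\bar\nu\big((\eta_0-\rho)\varphi\big)+o(E),\tag{4.2}$$
$$\bar\nu(\mathcal L^0\varphi)=\lambda\bar\nu(\varphi)+o(E^2),\qquad\lambda=O(E^2).\tag{4.3}$$

We may assume that $\bar\nu$ converges on local functions to a probability $\nu$ on $\{0,1\}^{\mathbb Z}$. This limit is shift-invariant by (4.2) and reversible by (4.1). Hence
$$\nu=\int_{[0,1]}\pi_r\,m(dr)$$
for some probability $m$.

**Step 2: the limiting form.** Let $\mathcal C$ be the linear span of the functions $c_y\psi$, with $\psi$ local and odd at $y$. By (4.1) and (4.2), $\bar\nu(f)=O(E)$ for $f\in\mathcal C$. Since $\mathcal C$ has countable dimension, we may assume that $\bar\nu(f)/E$ converges for every $f\in\mathcal C$.

If $f$ involves only bonds $y\ge1$, then $(\eta_0-\rho)f\in\mathcal C$. By (4.2), $f$ and $\tau_1f$ then give the same limit. Therefore
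$$\ell(f)=\lim E^{-1}\bar\nu(\tau_if),\qquad i\text{ fixed and large enough},$$
defines a shift-invariant linear functional on $\mathcal C$.

For $f=c_0\psi$ we may take $i=1$. Then (4.1) and (4.2) give $|\ell(c_0\psi)|\le C\nu(\psi^2)^{1/2}$. Lemma A.1 provides a closed $v\in L^2(\nu)$ such that
$$\ell(c_y\psi)=-\tfrac12\nu(c_y\,\psi\,\tau_yv).\tag{4.4}$$
For $m$-almost every $r\in(0,1)$, $v$ is a closed element of $\mathcal H_r$. By (2.2),
$$v\in a(r)s_0+\mathcal E_r$$
for some number $a(r)$. By Lemma A.2, $a(r)(1-r)p(r)=B_{1,r}(v)$. Thus $a$ is measurable and $a(r)(1-r)p(r)$ is $m$-integrable. We put $a(0)=a(1)=0$; all odd functions vanish under $\pi_0$ and $\pi_1$.

**Step 3: the current.** Let $\psi$ be local and odd at $y\ge1$. We expand $e^{Es_y/2}$ in (A2). The function $\psi\,\tau_y(\kappa^E/\kappa^0-1)$ is odd at $y$ and tends to zero in a fixed finite-dimensional space, so it contributes $o(E)$. Hence
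$$E^{-1}\bar\nu(c_y^E\psi)\to\tfrac12\nu\big(c_y(s_y-\tau_yv)\psi\big).\tag{4.5}$$

Let $f$ be local and supported in $[2,\infty)$. Since $\nu(c_0s_0f)=0$, (4.3) gives $\bar\nu(\mathcal L_Ef)=o(E)$. By (4.5),
$$\sum_y\nu\big(c_y(s_y-\tau_yv)\nabla_yf\big)=0.$$
By shift invariance this holds for every local $f$.

Replace $f$ by $f\,G(\bar\eta_i)$, where $G\in C^1[0,1]$ and $\bar\eta_i$ is the density in $[-i,i]$. The gradient of the new factor is $O(1/i)$ on two bonds and zero elsewhere. Letting $i\to\infty$ gives
$$\int G(r)\,\langle s_0-v,\nabla_0\Gamma_f\rangle_r\,m(dr)=0 .$$
So $s_0-v$ is orthogonal to $\mathcal E_r$ for almost every $r$. It is therefore $1-a(r)$ times the projection of $s_0$ on $\mathcal E_r^\perp$, and
$$\langle s_0-v,s_0\rangle_r=(1-a(r))\,\sigma(r).\tag{4.6}$$

Next we use (4.3) with $\varphi=1$ and with $\varphi=\eta_1$. Since $s_0\eta_0=\frac12(s_0^2+s_0)$, we get respectively
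$$\lambda/\theta=\bar\nu(c_0^Es_0)+\tfrac\theta2\nu(c_0s_0^2)+o(E),$$
$$\bar\nu(c_1^Es_1)=\bar\nu(c_0^Es_0)+\tfrac\theta2\nu(c_0s_0^2)+o(E).$$
Comparing these and using (4.5) and (4.6), we find
$$\lim\frac{\lambda}{\theta E}=\int(1-a)\,\sigma\,dm.\tag{4.7}$$

**Step 4: integration by parts.** Lemma A.2 provides local functions $\varphi_j$, $j\geq0$, with $\pi_r(\varphi_j)=p(r)^j$ and $\tau_1\varphi_j-\varphi_j\in\mathcal C$. We compute $\ell(\tau_1\varphi_j-\varphi_j)$ in two ways.

By (4.4) and Lemma A.2, it equals $\int j\,a(r)(1-r)p(r)^j\,dm$.

By (4.2), it equals $K\nu((\eta_0-\rho)\tau_i\varphi_j)$ for all large $i$. As $i\to\infty$, this tends to $K\int(r-\rho)p(r)^j\,dm$.

Thus, for every polynomial $Q$,
$$\int a(r)(1-r)p(r)\,Q'(p(r))\,m(dr)=K\int(r-\rho)\,Q(p(r))\,m(dr).\tag{4.8}$$
The choice $Q=1$ gives $\rho=\int r\,dm\in[0,1]$.

Now define $Q$ on $[0,p(1)]$ by $Q(0)=0$ and
$$Q'(p(r))=\frac{\sigma(r)}{(1-r)p(r)}.$$
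By Lemmas A.2 and A.3, $Q'$ is positive, bounded and continuous on the open interval. It is therefore a bounded pointwise limit of polynomials there, and (4.8) extends to this $Q$ by dominated convergence.

The function $\Psi=Q\circ p$ is continuous and strictly increasing. Combining (4.7), (4.8) and $\int(r-\rho)\,dm=0$, we obtain
$$\lim\frac\lambda{|\theta|E}=\int\Big[\operatorname{sgn}(K)\,\sigma(r)-|K|(r-\rho)\big(\Psi(r)-\Psi(\rho)\big)\Big]m(dr).$$
The theorem follows with
$$\delta(k)=\max_{r,r'\in[0,1]}\Big\{|\sigma(r)-\sigma(r')|-k(r-r')\big(\Psi(r)-\Psi(r')\big)\Big\}.$$
By compactness and the continuity of $\sigma$, this tends to $0$ as $k\to\infty$. ∎

## 5. Proof of Theorem 3–(i)

Since $\sigma$ is continuous, it suffices to treat sequences with $E\to0$, $L\to\infty$ and $N/L\to\rho$. Fix $K\ne0$.

On the configurations with $N$ particles, $\mathcal L^0$ is an irreducible matrix with nonnegative off-diagonal entries. Let $\lambda$ be its Perron eigenvalue and $\nu_0$ a positive left eigenvector. Define $\nu_x$ by (T1) with $\rho_x=N/L$. This is consistent around the ring because $\sum_x(N/L-\eta_x)=0$.

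A direct check gives
$$\mathcal L^x(e^{-\theta\eta_{x+1}}\varphi)=e^{-\theta\eta_{x+1}}\mathcal L^{x+1}\varphi.$$
So $\nu_x$ is a left eigenvector of $\mathcal L^x$ with the same eigenvalue. After normalization, we have a tilted family with error zero.

Let $Y_t$ be the net number of jumps across bond $0$ up to time $t$ in the stationary process. By Jensen's inequality,
$$e^{\theta J_{L,N}(E)t}\le\mathbb E\,e^{\theta Y_t}=\mu^E_{L,N}\big(e^{t\mathcal L^0}1\big).$$
Letting $t\to\infty$ gives $\theta J_{L,N}(E)\le\lambda$. Theorem 2, applied with $K$ and with $-K$, now yields
$$\limsup\Big|\frac{J_{L,N}(E)}E-\sigma(\rho)\Big|\le\delta(|K|).$$
We conclude by letting $|K|\to\infty$. ∎

## 6. Proof of Theorem 4

We first need regularity in time.

**Lemma 6.1.** *For each $K\neq0$ there is $C$ such that, for all small $E$, all initial heights $h$, and all $x$ and $t$,*
$$\mathbb E_h\,e^{\theta(h_t(x)-h(x))}\le CE^{-3}e^{CE^2t}.$$

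*Proof.* Take $x=0$. Put $w_y=e^{-2|\theta y|}$ and $W(h)=\sum_yw_ye^{\theta h(y)}$, so that
$$e^{\theta h(0)}\le W(h)\le CE^{-1}e^{\theta h(0)}.$$
By (2.3), the semigroup $P_t$ of the height process satisfies $e^{-CEt}W\le P_tW\le e^{CEt}W$. Define
$$\mathcal R(\lambda)=\sup_h\frac1{W(h)}\int_0^\infty e^{-\lambda t}P_tW(h)\,dt.$$
This function is nonincreasing, tends to zero at $+\infty$, and is infinite for $\lambda\le-CE$. The resolvent series gives $\mathcal R(\lambda-E^2)\le2\mathcal R(\lambda)$ whenever $\mathcal R(\lambda)\le\frac12E^{-2}$. Hence the number
$$\lambda=\tfrac12E^2+\inf\{\lambda':\mathcal R(\lambda')\le E^{-2}\}$$
satisfies $\frac12E^{-2}\le\mathcal R(\lambda)\le E^{-2}$.

Choose $h$ for which the ratio defining $\mathcal R(\lambda)$ is at least $\frac14E^{-2}$. With a common normalizing constant, let
$$\nu_y(\varphi)\propto w_y\int_0^\infty e^{-\lambda t}\,\mathbb E_h\big[e^{\theta h_t(y)}\varphi(\eta_t)\big]dt.$$
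By (2.3) and integration by parts in time, this is a tilted family with $A=2$, eigenvalue $\lambda$ and error at most $4E^2$. Theorem 1 gives $|\lambda|\le CE^2$.

Restricting the integral in $\mathcal R(\lambda)$ to $[t,t+1]$, we obtain $P_tW\le CE^{-2}e^{CE^2t}W$. This proves the lemma. ∎

*Proof of Theorem 4.* Fix $K\ne0$, let $\varsigma=\operatorname{sgn}K$, and define the deterministic function
$$U_M(t,x)=\frac1{|\theta|M}\log\mathbb E\exp\{\theta h_{tM/E}(\lfloor Mx\rfloor)\}.$$
We use the Markov property and Lemma 6.1 for $K$, and for $-K$ together with Jensen's inequality. Since $\log(1/E)=o(ME)$, this gives
$$|U_M(t,x)-U_M(t',x')|\le C|t-t'|+|x-x'|+o(1).$$
Along subsequences, $U_M$ therefore converges locally uniformly to a Lipschitz function $U$ with $U(0,\cdot)=\varsigma u_0$. We claim that, in the viscosity sense,
$$\partial_tU\le\varsigma\,\sigma(-\varsigma\,\partial_xU)+\delta(|K|).\tag{6.1}$$

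Suppose that a smooth function with gradient $(\alpha,\beta)$ touches $U$ from above at $(t_0,x_0)$, where $t_0>0$. Put
$$\psi_1(t)=\alpha t+b(t-t_0)^2,\qquad\psi_2(x)=\beta x+b\sqrt{1+(x-x_0)^2}.$$
Let $I=[t_0/2,2t_0]$. For $b$ large, $U-\psi_1-\psi_2$ has a strict maximum over $I\times\mathbb R$ at $(t_0,x_0)$, and decreases at least linearly as $|x|\to\infty$. With a common normalizing constant, define
$$\nu_y(\varphi)\propto\int_{(M/E)I}e^{-|\theta|M[\psi_1(tE/M)+\psi_2(y/M)]}\;\mathbb E\big[e^{\theta h_t(y)}\varphi(\eta_t)\big]\,dt.$$

Consider the mass coming from outside any fixed neighbourhood of $(t_0,x_0)$, and the boundary terms at the two ends of the time interval. By the convergence of $U_M$ and its Lipschitz bound in $x$, after normalization these are at most $(M/E)^Ce^{-cME}$. Our assumption on $M$ makes this smaller than every power of $E$.

Property (T1) holds with $\rho_y=-\varsigma M[\psi_2((y+1)/M)-\psi_2(y/M)]$, and the concentration just noted gives $\sum_y|\nu_y|\,|\rho_y+\varsigma\beta|\to0$. By (2.3) and integration by parts in time, (T2) holds with $\lambda=|\theta|E\alpha$ and $\varepsilon=o(E^2)$. Theorem 2 gives $\alpha\le\varsigma\sigma(-\varsigma\beta)+\delta(|K|)$, which proves (6.1).

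For $G$ continuous, Lipschitz viscosity sub- and supersolutions of $\partial_tU=G(\partial_xU)$ that are ordered at time zero remain ordered [I]. The function $\varsigma u+\delta(|K|)t$ solves (6.1) with equality, so $U\le\varsigma u+\delta(|K|)t$.

Write $X=M^{-1}h_{tM/E}(\lfloor Mx\rfloor)-u(t,x)$. By Jensen's inequality,
$$\mathbb E(\varsigma X)_+\le\frac1{|\theta|M}\log\big(1+\mathbb Ee^{\theta MX}\big)\le\delta(|K|)\,t+o(1).$$
We take both signs of $K$ and let $|K|\to\infty$. ∎

## 7. Proof of Theorem 3–(ii)

Take $E_k\downarrow0$ and $\mu_k\in\mathcal I_{E_k}$, and normalize $h_0(0)=0$. By the ergodic theorem, we can choose $M_k\ge E_k^{-2}$ so large that the set
$$G_k=\Big\{\eta:\ \sup_{|x|\le k}\big|M_k^{-1}h_0(\lfloor M_kx\rfloor)+\rho(\eta)x\big|\le1/k\Big\}$$
has $\mu_k$-probability at least $1-E_k^2$.

The solution with initial value $-\rho x$ is $-\rho x+\sigma(\rho)t$. Apply Theorem 4 to arbitrary sequences $\eta^{(k)}\in G_k$, along subsequences on which the densities converge. This gives
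$$\sup_{\eta\in G_k}\Big|M_k^{-1}\mathbb E_\eta\,h_{M_k/E_k}(0)-\sigma(\rho(\eta))\Big|\to0.$$
Outside $G_k$ the same difference is at most $C/E_k$, because the rates are bounded.

We integrate with respect to $\mu_k$. By stationarity, $\mathbb E_{\mu_k}h_t(0)=t\,\mu_k(c_0^{E_k}s_0)$, and the claim follows. ∎

## Appendix A. Lemmas on the equilibrium gas

Recall the space $\mathcal C$ from Section 4. If $f=\sum_yc_y\psi_y\in\mathcal C$ and $F$ is local, reversibility gives
$$\pi_r(Ff)=-\tfrac12\sum_y\pi_r(c_y\psi_y\nabla_yF).\tag{A.1}$$
For $\xi\in\{0,1\}^\Lambda$ put $f_\xi=e^{H_\Lambda(\xi)}\mathbf 1\{\eta|_\Lambda=\xi\}$. If $y$ is interior to $\Lambda$, then $(f_{\xi^y}-f_\xi)/c_y$ is odd at $y$. Hence $f_{\xi^y}-f_\xi\in\mathcal C$.

**Lemma A.1.** *Let $\nu$ be a mixture of the $\pi_r$. Let $\ell$ be a shift-invariant linear functional on $\mathcal C$ such that $\ell(c_0\psi)^2\le\frac b2\nu(c_0\psi^2)$ for all local $\psi$ odd at $0$. Then (4.4) holds for some $v$ that is odd at $0$, is closed $\nu$-almost surely, and satisfies $\frac12\nu(c_0v^2)\le b$.*

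*Proof.* The Riesz theorem and shift invariance give $v$, so only closedness needs proof. By reversibility, $\nu(f_{\xi^y}u)=\nu(f_\xi\,u(\eta^y))$ for integrable $u$. Hence
$$\ell(f_{\xi^y}-f_\xi)=\nu(f_\xi\,\tau_yv).$$
Sum this identity along a closed path that starts at $\xi$ and uses interior bonds $x_1,\dots,x_j$. The left side telescopes to zero, and the right side equals
$$\nu\Big(f_\xi\sum_{i=1}^j(\tau_{x_i}v)(\eta^{(i-1)})\Big).$$
Since $\Lambda$ can be taken arbitrarily large, the inner sum vanishes almost surely. ∎

The next lemma is related to Nagahata's construction of gradient rates in dimension one [N].

**Lemma A.2.** *There are a continuous, strictly increasing function $p$ on $[0,1]$ with $cr\le p(r)\le Cr$, and local functions $\varphi_j$, $j\ge0$, such that*
$$\pi_r(\varphi_j)=p(r)^j,\qquad\tau_1\varphi_j-\varphi_j=\sum_yc_y\psi_{j,y}\in\mathcal C.$$
*For $0<r<1$, the functional $B_{j,r}(v)=-\frac12\sum_y\pi_r(c_y\psi_{j,y}\tau_yv)$ vanishes on $\mathcal E_r$, and $B_{j,r}(s_0)=j(1-r)p(r)^j$.*

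*Proof.* Let $\varphi_0=1$. For $j\ge1$, let $\hat\eta$ be obtained from $\eta$ by deleting the sites $1,\dots,j$ and joining the two remaining halves. Put
$$\varphi_j(\eta)=\eta_1\cdots\eta_j\,e^{H(\eta)-H(\hat\eta)}.$$
The energies are computed in a large interval and in the correspondingly shortened one. Their difference is a local function.

Let $Z_L$ be the grand canonical partition function on a ring of size $L$. The mean of $\varphi_j$ on that ring is $e^{j\gamma}Z_{L-j}/Z_L$. Letting $L\to\infty$ gives $\pi_r(\varphi_j)=p^j$ with $p=e^{\gamma-P(\gamma)}$. Thus $dp/d\gamma=(1-r)p>0$. The formula $p(r)=\pi_r(\varphi_1)$ gives the bounds on $p$ and its continuity up to the endpoints.

The difference $\tau_1\varphi_j-\varphi_j$ vanishes unless $(\eta_1,\dots,\eta_{j+1})$ is $(1,\dots,1,0)$ or $(0,1,\dots,1)$. Let $\xi$ and $\xi'$ be configurations in a large interval that show these two patterns and agree elsewhere. Deleting the block of $j$ particles from either gives the same configuration $\hat\xi$. Therefore
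$$\tau_1\varphi_j-\varphi_j=\sum_\xi e^{-H(\hat\xi)}(f_{\xi'}-f_\xi).$$
Since $\xi'$ is reached from $\xi$ by $j$ exchanges, this function lies in $\mathcal C$.

For a local $f$, apply (A.1) with $F=\sum_{|x|\le i}\tau_xf$. For large $i$,
$$B_{j,r}(\nabla_0\Gamma_f)=\operatorname{Cov}_{\pi_r}(\tau_{-i-1}f-\tau_if,\varphi_j),$$
and this tends to $0$ as $i\to\infty$. Taking instead $F=\sum_{|x|\le i}x\eta_x$ and summing by parts, we get
$$B_{j,r}(s_0)=\sum_x\operatorname{Cov}_{\pi_r}(\eta_x,\varphi_j)=\frac d{d\gamma}p^j=j(1-r)p^j.\qquad∎$$

The following facts are known [VY]; we include a short proof.

**Lemma A.3.** *The function $\sigma$ is continuous on $[0,1]$, positive on $(0,1)$, and at most $Cr(1-r)$.*

*Proof.* The upper bound follows by taking $f=0$ in (2.1). Since $B_{1,r}(s_0)\ne0$, we have $s_0\notin\mathcal E_r$, which gives positivity. As an infimum of continuous functions, $\sigma$ is upper semicontinuous.

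For lower semicontinuity, let $r_k\to r\in(0,1)$ with $\sigma(r_k)\to b$. Choose $u_k=s_0+\nabla_0\Gamma_{f_k}$ with $\|u_k\|^2_{r_k}\to b$. By (A.1), the formula
$$\ell_k\Big(\sum_yc_y\psi_y\Big)=-\tfrac12\sum_y\pi_{r_k}(c_y\psi_y\tau_yu_k)$$
defines a shift-invariant functional on $\mathcal C$. Apply Lemma A.1 to a limit point of these functionals. We get a closed $v\in\mathcal H_r$ with $\|v\|_r^2\le b$ and $B_{1,r}(v)=(1-r)p(r)$. By (2.2) and Lemma A.2, $v\in s_0+\mathcal E_r$. Hence $\sigma(r)\le b$. ∎
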